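\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\hG}{\widehat{\G}}
\newcommand{\DD}{\ell^\infty(\G)}
\newcommand{\DO}{\ell^1(\G)}
\newcommand{\LL}{L^\infty(\hG)}
\newcommand{\Pol}{\mathrm{Pol}(\hG)}
\newcommand{\Irr}{\mathrm{Irr}(\hG)}
\newcommand{\Gi}{\G_{\mathrm{icc}}}
\newcommand{\sN}{\mathsf N}
\newcommand{\id}{\mathrm{id}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vtp}{\,\overline{\otimes}\,}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
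\DeclareMathOperator{\supp}{supp}

\title[The Choquet--Deny theorem for discrete quantum groups]{The Choquet--Deny theorem for discrete quantum groups and faithfulness of their SAT actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the countable discrete quantum groups whose noncommutative Poisson boundaries are all trivial: they are the ones without non-trivial ICC quotients. This extends a theorem of Frisch, Hartman, Tamuz and Vahidi Ferdowsi from groups to quantum groups. The main step is to show that a discrete quantum group of Kac type acts faithfully on one of its Poisson boundaries if and only if its von Neumann algebra is a factor.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

One of the oldest questions about random walks asks which groups carry non-constant bounded harmonic functions. A countable group is called \emph{Choquet--Deny} if it carries none for any generating probability measure, that is, if all of its Poisson boundaries are trivial. Abelian groups have this property \cite{CD}, as do nilpotent groups \cite{DM} and, more generally, groups without non-trivial ICC quotients \cite{LZ,Jaw04}. Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV} proved that there are no other examples. Erschler and Kaimanovich \cite{EK} then showed that every ICC group acts freely on one of its Poisson boundaries.

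The same question stands at the origin of noncommutative boundary theory. Biane \cite{Biane} proved the Choquet--Deny theorem for duals of compact groups. Izumi \cite{Izumi}, who introduced Poisson boundaries of discrete quantum groups, found that it fails for quantum groups that are not of Kac type. It also fails for non-amenable ones \cite{KNR1}. As far as we know, no criterion has been available in the remaining case of amenable quantum groups of Kac type. For the boundaries of tracial von Neumann algebras defined by Das and Peterson \cite{DP}, Zhou \cite{Zhou} showed that the Choquet--Deny property characterizes type I. The Markov operators allowed there need not be convolution operators, and the two problems have different answers already for the Heisenberg group.

Strongly approximately transitive (SAT) actions were introduced by Jaworski \cite{Jaw94} as a tool for Choquet--Deny theorems. Kalantar, Khosravi and Moakhar \cite{KKM} extended them to quantum groups, and proved that stationary SAT states with a uniquely stationary model give minimal injective extensions of quantum group von Neumann algebras. Their applications concern quantum groups whose boundaries had already been identified. This leaves open which quantum groups admit non-trivial, or faithful, stationary SAT actions in the first place.

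We answer these questions. Call a discrete quantum group $\G$ \emph{ICC} if the counit is the only state in the center of the convolution algebra $\DO$. Our main result (Theorem~\ref{thm:CD}) states that a countable discrete quantum group is Choquet--Deny if and only if it has no non-trivial ICC quotient. Equivalently, it is of Kac type and no non-trivial closed quantum subgroup of $\hG$ has a factor as its von Neumann algebra. The substance of the theorem is a construction of boundaries that does not use amenability (Theorem~\ref{thm:main}): if $\G$ is of Kac type and $\LL$ is a factor, then $\G$ acts faithfully on the Poisson boundary of a symmetric random walk. Conversely, a faithful stationary SAT action forces $\LL$ to be a factor.

The proof in \cite{FHTV} rests on \emph{switching elements}. These are elements $g$ for which $a$ can be read off from the product $agb$ whenever $a$ and $b$ lie in a given finite set. A quantum group has no elements to choose from, and the convolution of two pure states is usually mixed. We therefore regard $\om\mapsto\om*\sigma*\om'$ as a noisy channel, and look for a state $\sigma$ and a completely positive map that decodes this channel for all $\om'$ of a given finite support. When enough irreducible representations of $\hG$ have large dimension, a random vector state works. This step borrows the Knill--Laflamme condition \cite{KL} and the random coding idea of quantum information theory (see e.g.\ \cite{HHWY}). When the dimensions stay bounded, randomness is of no use, and we recover only $\om*\kappa$ for a certain state $\kappa$. The point is that $\kappa$ is the same at all scales, so the error made at one scale can be treated as noise at the previous one. The scales are assembled by means of record times, as in \cite{FHTV,EK}.

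The paper has six further sections. Section~\ref{sec:prel} fixes notation. Section~\ref{sec:icc} introduces ICC quantum groups and proves a mixing property of their adjoint action. In Section~\ref{sec:sat} we show that stationary SAT actions factor through ICC quotients. Switching states are constructed in Section~\ref{sec:switch}, and the main theorems are proved in Section~\ref{sec:main}. Section~\ref{sec:ex} contains examples and an application to minimal injective extensions.

\section{Preliminaries}\label{sec:prel}

Our references are \cite{NT} for compact and discrete quantum groups and \cite{Izumi,KKSV,KKM} for their boundaries. Throughout, $\G$ is a discrete quantum group that is \emph{countable}, meaning that the set $\Irr$ of classes of irreducible representations of its compact dual $\hG$ is countable. Inner products are linear in the first variable.

\subsection*{Discrete quantum groups}
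A \emph{representation} is a finite dimensional unitary corepresentation $u=(u_{ij})$, acting on $H_u=\C^{d_u}$, with entries in the Hopf $*$-algebra $\Pol$. The tensor product $u\otimes v$ has entries $u_{ij}v_{kl}$. We fix a representative $u^s$ of each $s\in\Irr$, write $e$ for the trivial class, and write $\bar s$ for the conjugate of $s$. Then
\[
\DD=\prod_{s\in\Irr}B(H_s),
\]
with minimal central projections $p_s$ and normalized traces $\tr_s$. Each representation $u$ defines a normal $*$-representation $\pi_u$ of $\DD$ on $H_u$. The comultiplication is determined by $(\pi_u\otimes\pi_v)\Delta=\pi_{u\otimes v}$, and the counit is $\ep=\pi_e$. (The opposite convention gives an isomorphic quantum group.)

The predual $\DO$ is a Banach algebra with product $\om*\om'=(\om\otimes\om')\Delta$ and unit $\ep$. By a \emph{state on $\G$} we mean a state in $\DO$. Its support is $\supp\om=\{s:\om(p_s)\neq0\}$. For $F,F'\subset\Irr$, let $FF'$ be the set of irreducible constituents of the $u^s\otimes u^t$ with $s\in F$ and $t\in F'$. Then $\supp(\om*\om')\subset(\supp\om)(\supp\om')$. By Frobenius reciprocity,
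\begin{equation}\label{eq:frob}
\text{if $F,F'$ are finite, then $F\{s\}F$ meets $F'$ for only finitely many $s$.}
\end{equation}

A \emph{quotient} of $\G$ is a discrete quantum group $\HH$ given by a unital von Neumann subalgebra $\ell^\infty(\HH)\subset\DD$ with the restricted comultiplication. Equivalently, $\widehat\HH$ is a closed quantum subgroup of $\hG$. By Tannaka--Krein duality, every unital von Neumann subalgebra $\sN\subset\DD$ with $\Delta(\sN)\subset\sN\vtp\sN$ defines a quotient (see \cite{NY} and \cite[Section 2]{KKSV}). Restriction of functionals is a surjective homomorphism $\DO\to\ell^1(\HH)$, and it preserves the counit.

\subsection*{Actions and Poisson boundaries}
Let $\alpha:N\to\DD\vtp N$ be an action on a von Neumann algebra. For $\om\in\DO$ and $\nu\in N_*$, put $\om*\nu=(\om\otimes\nu)\alpha$. A normal state $\nu$ is \emph{$\mu$-stationary} if $\mu*\nu=\nu$. It is \emph{SAT} if the states $\om*\nu$, with $\om$ a state on $\G$, are norm dense in the normal states of $N$. An action with a SAT state is ergodic \cite[Proposition 4.3]{KKM}.

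The \emph{cokernel} of $\alpha$ is the von Neumann algebra generated by the slices $(\id\otimes\rho)\alpha(x)$, where $x\in N$ and $\rho\in N_*$. The set of these slices is invariant under left and right translations, so the cokernel defines a quotient of $\G$. Following \cite{KKSV}, we call $\alpha$ \emph{faithful} if its cokernel is $\DD$.

Write $P_\om=(\id\otimes\om)\Delta$. A state $\mu$ on $\G$ is \emph{generating} if $\sum_{n\geq1}2^{-n}\mu^{*n}$ is faithful. The \emph{Poisson boundary}
\[
H^\infty(\G,\mu)=\{x\in\DD: P_\mu(x)=x\}
\]
is a von Neumann algebra for the Choi--Effros product, and $\Delta$ restricts to an action on it \cite{Izumi,KNR2}. The restriction of $\ep$ is a $\mu$-stationary SAT state \cite[Section 4]{KKM}. It is faithful when $\mu$ is generating, because it agrees with every $\mu^{*n}$. The cokernel of this action is generated by the elements $P_\om(x)$ with $\om\in\DO$ and $x\in H^\infty(\G,\mu)$. In particular, it contains $H^\infty(\G,\mu)$.

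\begin{definition}
We say that $\G$ is \emph{Choquet--Deny} if $H^\infty(\G,\mu)=\C$ for every generating state $\mu$ on $\G$.
\end{definition}

\subsection*{Quantum groups of Kac type}
Suppose that $\G$ is of Kac type. The Haar state $\tau$ of $\hG$ is then a trace, and $\bar u=(u_{ij}^*)$ is a representation whenever $u$ is. The antipode $S$ of $\DD$ is given by $\pi_u(S(x))=\pi_{\bar u}(x)^{T}$, and a state $\mu$ is \emph{symmetric} if $\mu\circ S=\mu$. Every quotient of $\G$ is of Kac type, with the restricted antipode.

We regard $\Pol$ as a subspace of $H=L^2(\hG,\tau)$, and write $L(a)$ and $R(a)$ for left and right multiplication by $a$. For $\eta\in H_u$, put $u_{i\eta}=\sum_ju_{ij}\eta_j$. The orthogonality relations identify $H$ with $\bigoplus_s\C^{d_s}\otimes H_s$, by matching $\sqrt{d_s}\,u^s_{i\eta}$ with $e_i\otimes\eta$. We let $\DD$ act on the second legs, so that
\begin{equation}\label{eq:rep}
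x\,u_{i\eta}=u_{i,\pi_u(x)\eta}\qquad(x\in\DD)
\end{equation}
for every representation $u$. In particular, $p_e$ is the projection onto $\C1$. Let $E:B(H)\to\DD$ be the conditional expectation obtained by compressing to the summands and applying the normalized trace to the first legs.

If $\eta\in H_u$ is a unit vector, we call the family $(u_{i\eta})_i$ a \emph{column} of the state $\langle\pi_u(\cdot)\eta,\eta\rangle$. Every finitely supported state has a column whose entries are linear combinations of coefficients of the representations in its support.

\begin{lemma}\label{lem:col}
Let $(a_i)$ be a column of $\om$ and $(b_j)$ a column of $\om'$. Then:
\begin{enumerate}
\item[(i)] $\sum_ia_i^*a_i=\sum_ia_ia_i^*=1$, and $(a_ib_j)_{i,j}$ is a column of $\om*\om'$;
\item[(ii)] $\om(E(T))=\sum_i\langle Ta_i,a_i\rangle$ for $T\in B(H)$;
\item[(iii)] for $x\in\DD$,
\[
\sum_iL(a_i)^*xL(a_i)=(\om\otimes\id)\Delta(x),\qquad \sum_iR(a_i)^*xR(a_i)=(\id\otimes\om)\Delta(x).
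\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a_i=u_{i\eta}$. Part (i) follows from the unitarity of $u$ and $\bar u$ and the definition of $\Delta$. The right side of (ii) does not depend on the orthonormal basis of $H_u$, so we may assume that $u$ is a direct sum of representations $u^s$. Then (ii) is the definition of $E$.

For (iii), let $\om_k=\langle\pi_u(\cdot)\eta,e_k\rangle$ and $g\in\Pol$. Applying \eqref{eq:rep} to tensor products gives
\[
x(u_{i\eta}g)=\sum_ku_{ik}\,\big[(\om_k\otimes\id)\Delta(x)\,g\big],\qquad
x(gu_{i\eta})=\sum_k\big[(\id\otimes\om_k)\Delta(x)\,g\big]\,u_{ik}.
\]
Multiply by $u_{i\eta}^*$, on the left in the first equation and on the right in the second, and sum over $i$. The result follows from $\sum_iu_{i\eta}^*u_{ik}=\sum_iu_{ik}u_{i\eta}^*=\bar\eta_k$ and $\sum_k\bar\eta_k\om_k=\om$.
\end{proof}

\section{ICC quantum groups}\label{sec:icc}

A probability measure on a group $\Gamma$ is central in $\ell^1(\Gamma)$ exactly when it is invariant under conjugation. The next definition therefore agrees with the usual one for groups, except that it includes the trivial group.

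\begin{definition}
We say that $\G$ is \emph{ICC} if $\ep$ is the only state in the center of the algebra $\DO$.
\end{definition}

For a state $\psi$ on $\G$ with support projection $p\in\DD$, put
\[
\mathsf A_\psi=\{x\in\DD: xp=px=\ep(x)p\}.
\]
This is a von Neumann algebra on which $\psi=\ep$. It contains every von Neumann subalgebra on which $\psi=\ep$, since $\psi(|x-\ep(x)|^2)=0$ for all $x$ in such a subalgebra.

\begin{lemma}\label{lem:largest}
Every $\G$ has a largest ICC quotient, which we denote by $\Gi$.
\end{lemma}
\begin{proof}
The algebras $\ell^\infty(\HH)$ of all ICC quotients generate the algebra of a quotient $\Gi$. A central state $\psi$ on $\Gi$ restricts to a central state on each $\HH$, hence to the counit. So $\mathsf A_\psi$ contains every $\ell^\infty(\HH)$, and $\psi=\ep$.
\end{proof}

In the rest of this section $\G$ is of Kac type.

\begin{lemma}\label{lem:factor}
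The quantum group $\G$ is ICC if and only if $\LL$ is a factor.
\end{lemma}
\begin{proof}
The regular representation $\lambda(\om)=\sum_s(\om\otimes\id)(u^s)$ is an injective unital homomorphism $\DO\to\LL$ with weak* dense range. So if $\LL$ is a factor, the center of $\DO$ is $\C\ep$.

Otherwise there is a central $z\in\LL$ with $\tau(z)=0$ and $\tau(z^*z)=1$. By Lemma~\ref{lem:col}(iii), the state $\psi=\langle\,\cdot\,z,z\rangle$ commutes with all finitely supported states, and hence is central. Since $\psi(p_e)=0$, we have $\psi\neq\ep$.
\end{proof}

For a representation $u$, define operators on $H$ by
\[
U^u_{kj}\,a=\sum_iu_{ki}^*\,a\,u_{ji}\qquad(a\in\Pol).
\]
The matrix $U^u=(U^u_{kj})$ equals $\mathbf L^*\mathbf R$, where $\mathbf L_{ij}=L(u_{ji})$ and $\mathbf R_{ij}=R(u_{ji})$. Both $\mathbf L$ and $\mathbf R$ are unitary, because $u$ and $\bar u$ are. We also have $(U^u_{kj})^*=U^{\bar u}_{kj}$ and $U^u_{kj}1=\delta_{kj}1$, so each $U_{kj}^u$ commutes with $p_e$. For $s\in\Irr$ and $a,b\in\Pol$, let $C_s(a,b)$ be the $d_s\times d_s$ matrix with entries
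\[
C_s(a,b)_{kj}=\langle U^{s}_{kj}a,b^*\rangle=\sum_i\tau\big((u^s_{ki})^*\,a\,u^s_{ji}\,b\big).
\]
We write $\|X\|_2^2=\frac1d\sum_{k,j}|X_{kj}|^2$ for a $d\times d$ matrix $X$, and $\|\cdot\|_\HS$ for the unnormalized Hilbert--Schmidt norm.

The next proposition says that the adjoint action of an ICC quantum group is weakly mixing. The passage from (i) to (ii) is the usual minimal norm argument; see \cite{Vis} for weak mixing of quantum group actions in general.

\begin{proposition}\label{prop:mix}
Let $\G$ be an ICC discrete quantum group of Kac type.
\begin{enumerate}
\item[(i)] If a positive trace class operator $T$ on $H$ commutes with all $U^u_{kj}$ and satisfies $T1=0$, then $T=0$.
\item[(ii)] If $\G$ is non-trivial, there are pairwise distinct $s_n\in\Irr$ such that
\[
\|C_{s_n}(a,b)-\tau(a)\tau(b)1\|_2\to0\qquad\text{for all }a,b\in\Pol.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
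(i) The hypothesis gives $\mathbf L(1\otimes T)\mathbf L^*=\mathbf R(1\otimes T)\mathbf R^*$. Multiply the $(i,l)$ entries by $\eta_i\bar\eta_l$ and sum. For the column $a_j=u_{j\eta}$ we obtain
\[
\sum_jL(a_j)TL(a_j)^*=\sum_jR(a_j)TR(a_j)^*.
\]
By Lemma~\ref{lem:col}(iii), the positive functional $\psi=\Tr(T\,\cdot\,)$ on $\DD$ is central in $\DO$. It is therefore a multiple of $\ep$. As $\psi(p_e)=0$, we get $\psi=0$ and $T=0$.

(ii) For a Hilbert--Schmidt operator $T$, put
\[
\Phi_u(T)=(\tr\otimes\id)\big(U^u(1\otimes T)(U^u)^*\big)=\frac1{d_u}\sum_{k,j}U^u_{kj}T(U^u_{kj})^*.
\]
In the Hilbert space $L^2(\tr\otimes\Tr)$, the element $1\otimes\Phi_u(T)$ is the orthogonal projection of $U^u(1\otimes T)(U^u)^*$ onto the operators of the form $1\otimes T'$. Hence $\Phi_u$ is a contraction, and $\Phi_u(T)=T$ implies that $T$ commutes with all $U^u_{kj}$. Moreover, $\Phi_u$ preserves positivity and the trace, and depends only on the class of $u$. It is a convex combination of the $\Phi_s$ with $s$ contained in $u$, and $\Phi_v\Phi_u=\Phi_{u\otimes v}$.

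Let $Q\leq1-p_e$ be a finite rank projection. The closed convex hull of $\{\Phi_s(Q):s\in\Irr\}$ is invariant under every $\Phi_u$, and consists of positive trace class operators vanishing at $1$. Its element of least Hilbert--Schmidt norm is fixed by every $\Phi_u$, so it is zero by (i). Consequently the non-negative numbers
\[
\Tr(\Phi_s(Q)Q)=\frac1{d_s}\sum_{k,j}\|QU^s_{kj}Q\|_\HS^2
\]
have infimum zero.

Choose finite sums $Q_n$ of the projections $p_t$ that increase to $1-p_e$, and choose $s_n$ with $\Tr(\Phi_{s_n}(Q_n)Q_n)<1/n$. If $\tau(a)=\tau(b)=0$, then $a,b^*\in Q_nH$ for large $n$, so $\|C_{s_n}(a,b)\|_2\to0$. The general case follows because the $U^s_{kj}$ commute with $p_e$.

Finally, $U^s$ restricts to a unitary on $\C^{d_s}\otimes(1-p_e)H\neq0$. So for fixed $s$ the sequence $\Tr(\Phi_s(Q_n)Q_n)$ increases to a non-zero limit. Each $s$ thus occurs only finitely often among the $s_n$, and we pass to a subsequence.
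\end{proof}

\section{Stationary SAT states}\label{sec:sat}

In this section $\G$ need not be of Kac type. We show that finite conjugacy classes, in the sense of Section~\ref{sec:icc}, act trivially on stationary SAT systems. For groups this is the direction proved in \cite{LZ,Jaw04}. The argument follows the pattern of \cite[Lemma 5.1]{KKM}, but needs uniqueness only among \emph{normal} stationary states, and that comes for free.

\begin{proposition}\label{prop:coker}
Let $\mu$ be a generating state on $\G$, and let $\alpha$ be an action of $\G$ on $N$ that admits a faithful $\mu$-stationary SAT state $\nu$. Then the quotient of $\G$ defined by the cokernel of $\alpha$ is ICC.
\end{proposition}
\begin{proof}
The action $\alpha$ is also an action of this quotient, and all hypotheses pass to it. So we may assume that $\alpha$ is faithful.

We first check that $\nu$ is the only normal $\mu$-stationary state. Let $T=(\mu\otimes\id)\alpha$, so that $T^n=(\mu^{*n}\otimes\id)\alpha$ and $\nu\circ T=\nu$. If $x=x^*$ and $Tx=x$, then
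\[
(\mu^{*n}\otimes\nu)\big((\alpha(x)-1\otimes x)^2\big)=\nu(T^n(x^2))-\nu(x^2)=0\qquad(n\geq1).
\]
Since $\mu$ is generating and $\nu$ is faithful, $\alpha(x)=1\otimes x$. By ergodicity, $x$ is a scalar. Now for any $x\in N$, a weak* cluster point of the Ces\`aro means of $T^nx$ is fixed by $T$, hence is a scalar. Every normal stationary state takes this scalar as its value at $x$, which proves uniqueness.

Let $\psi$ be a central state on $\G$. Then $\psi*\nu$ is normal and $\mu$-stationary, so $\psi*\nu=\nu$. Hence
\[
\psi*(\om*\nu)=\om*(\psi*\nu)=\om*\nu\qquad(\om\in\DO).
\]
Since $\nu$ is SAT, this gives $(\psi\otimes\id)\alpha=\id$. It follows that $(\psi\otimes\id)(|\alpha(x)-1\otimes x|^2)=0$ for all $x\in N$. Thus $\alpha(x)(p\otimes1)=p\otimes x$, where $p$ is the support projection of $\psi$. As $(\ep\otimes\id)\alpha=\id$, every slice $y=(\id\otimes\rho)\alpha(x)$ satisfies $yp=\ep(y)p$. The set of slices is self-adjoint, so it lies in $\mathsf A_\psi$. By faithfulness, $\mathsf A_\psi=\DD$ and $\psi=\ep$.
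\end{proof}

The next fact is due to Izumi \cite{Izumi}. We recall its short proof.

\begin{proposition}\label{prop:Izumi}
A Choquet--Deny discrete quantum group is of Kac type.
\end{proposition}
\begin{proof}
Let $h$ be the Haar state of $\hG$. Each irreducible $v$ can be written in an orthonormal basis for which
\[
h(av_{ij})=q_i^{-1}q_j^{-1}h(v_{ij}a)\qquad(a\in\Pol),
\]
where $q_i>0$ and $\sum_iq_i=\sum_iq_i^{-1}=\dim_qv$. The quantum group is of Kac type exactly when all these numbers equal $1$ (see \cite[Chapter 1]{NT}).

Define a state on $\G$ by $\phi_v(x)=(\dim_qv)^{-1}\sum_jq_j\pi_v(x)_{jj}$. For $a\in\Pol$, define $\Theta(a)\in\DD$ by $\pi_u(\Theta(a))_{ij}=\sum_kh(u_{ki}^*au_{kj})$. For every $b\in\Pol$ we have
\[
\sum_{j,l}q_j\,h(v_{lj}^*bv_{lj})=\sum_{j,l}q_l^{-1}h(v_{lj}v_{lj}^*b)=(\dim_qv)\,h(b).
\]
Hence $P_{\phi_v}(\Theta(a))=\Theta(a)$. A convex combination of all the $\phi_v$ with non-zero weights is faithful. So the Choquet--Deny property forces $\Theta(a)=h(a)1$ for all $a$.

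The diagonal entries of this identity at $v$ give $\sum_kq_k^{-1}v_{ki}v_{ki}^*=q_i1$. Applying the counit of $\Pol$, we get $q_i^{-1}=q_i$.
\end{proof}

\section{Switching states}\label{sec:switch}

Throughout this section $\G$ is a non-trivial ICC discrete quantum group of Kac type. By Proposition~\ref{prop:mix}(ii), $H$ is infinite dimensional. For $g\in H\otimes\C^r\otimes H$ and $a,b\in\Pol$, write
\[
a\,g\,b=(L(a)\otimes1\otimes R(b))g.
\]
In this bimodule the left and right multiplications act on separate legs. We first find columns in $H$ that behave asymptotically like vectors of this bimodule.

\begin{lemma}\label{lem:gram}
There exist a state $\kappa$ on $\G$, pairwise distinct $s_n\in\Irr$, symmetric states $\sigma_n$ supported in $\{s_n,\bar s_n\}$ with columns $(r_n^{-1/2}c_{n,j})_{j=1}^{r_n}$, and vectors $g_{n,1},\dots,g_{n,r_n}$ in $H\otimes\C^{r_n}\otimes H$, such that
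\begin{equation}\label{eq:kappa}
\frac1{r_n}\sum_j\langle(x\otimes1\otimes1)g_{n,j},g_{n,j}\rangle=\kappa(x)\qquad(x\in\DD,\ n\geq1)
\end{equation}
and
\begin{equation}\label{eq:gram}
\lim_n\frac1{r_n}\sum_{j,k}\big|\langle a\,c_{n,j}\,b,c_{n,k}\rangle-\langle a\,g_{n,j}\,b,g_{n,k}\rangle\big|^2=0\qquad(a,b\in\Pol).
\end{equation}
\end{lemma}
\begin{proof}
Take $s_n$ from Proposition~\ref{prop:mix}(ii). After passing to a subsequence, $d_{s_n}$ either tends to infinity or is constant. We drop the index $n$ where possible, and write $s=s_n$, $v=u^{s}$, $d=d_s$ and $f_{ji}=\sqrt d\,v_{ji}$. Both $(f_{ji})$ and $(f_{ji}^*)$ are orthonormal families in $H$.

\smallskip
\emph{Case 1: $d\to\infty$.} For a unit vector $\xi\in\C^d$, put $f_j=\sum_if_{ji}\xi_i$. Let $r=2d$, and let $c_1,\dots,c_r$ be the list $f_1,\dots,f_d,f_1^*,\dots,f_d^*$. Then $(r^{-1/2}c_j)$ is the column given by the representation $v\oplus\bar v$ and the vector $2^{-1/2}(\xi\oplus\bar\xi)$. The corresponding state $\sigma$ is symmetric. Put $g_j=1\otimes e_j\otimes1$. Then \eqref{eq:kappa} holds with $\kappa=\ep$, and $\langle ag_jb,g_k\rangle=\delta_{jk}\tau(a)\tau(b)$.

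Choose $\xi$ uniformly at random on the unit sphere. We use the fourth moment formula
\[
\EE\,\xi_i\xi_l\bar\xi_{i'}\bar\xi_{l'}=\frac{\delta_{ii'}\delta_{ll'}+\delta_{il'}\delta_{li'}}{d(d+1)}.
\]
For a $d\times d$ matrix $B$, it gives
\[
\EE\Big|\sum_{i,l}B_{il}\xi_i\bar\xi_l\Big|^2=\frac{|\Tr B|^2+\|B\|_\HS^2}{d(d+1)},\qquad
\EE\Big|\sum_{i,l}B_{il}\xi_i\xi_l\Big|^2\leq\frac{2\|B\|_\HS^2}{d(d+1)}.
\]

Let $T=L(a)R(b)-\tau(a)\tau(b)$, and apply the first formula to the matrices $B^{jk}_{il}=\langle Tf_{ji},f_{kl}\rangle$. We have
\[
\Tr B^{jk}=d\,\big(C_s(a,b)-\tau(a)\tau(b)1\big)_{kj},\qquad\sum_{j,k}\|B^{jk}\|_\HS^2\leq d^2\|T\|^2.
\]
Therefore
\begin{equation}\label{eq:diag}
\EE\,\frac1d\sum_{j,k}\big|\langle af_jb,f_k\rangle-\delta_{jk}\tau(a)\tau(b)\big|^2\leq\|C_s(a,b)-\tau(a)\tau(b)1\|_2^2+\frac{\|T\|^2}d.
\end{equation}
The second formula, applied to the matrices with entries $\langle af_{ji}b,f_{kl}^*\rangle$, gives in the same way
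\begin{equation}\label{eq:off}
\EE\,\frac1d\sum_{j,k}|\langle af_jb,f_k^*\rangle|^2\leq\frac{2\|a\|^2\|b\|^2}d.
\end{equation}
The two remaining blocks in \eqref{eq:gram} reduce to these, because
\[
\langle af_j^*b,f_k^*\rangle=\langle bf_ka,f_j\rangle,\qquad\langle af_j^*b,f_k\rangle=\overline{\langle a^*f_kb^*,f_j^*\rangle}.
\]
The right sides of \eqref{eq:diag} and \eqref{eq:off} tend to zero. So the expected value of the expression in \eqref{eq:gram} tends to zero for each pair $a,b$. Since $\Pol$ has a countable basis, a diagonal argument gives a subsequence and vectors $\xi_n$ for which \eqref{eq:gram} holds on all pairs of basis elements. By bilinearity it then holds for all $a,b$.

\smallskip
\emph{Case 2: $d$ is constant.} Let $r=2d^2$, and let $c_1,\dots,c_r$ list all the $f_{ji}$ and all the $f_{ji}^*$. Then $(r^{-1/2}c_j)$ is a column of the symmetric state $\sigma=\frac12(\tr_s+\tr_{\bar s})$, and
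\begin{equation}\label{eq:avg}
\frac1r\sum_j\langle ac_{n,j}b,c_{n,j}\rangle=\tfrac12\big(\tr C_{s_n}(a,b)+\tr C_{s_n}(b,a)\big)\longrightarrow\tau(a)\tau(b).
\end{equation}
Pass to a subsequence along which $\langle ac_{n,j}b,c_{n,k}\rangle$ converges for all $a,b,j,k$. Let $c_{\infty,j}$ be the unit vector represented by $(c_{n,j})_n$ in a Hilbert space ultrapower $H^{\mathcal U}$. By \eqref{eq:avg},
\[
\sum_j\Big\|\sum_la_l\,c_{\infty,j}\,b_l\Big\|^2=r\,\Big\|\sum_la_l\otimes b_l\Big\|^2_{H\otimes H}
\]
for all finite families $a_l,b_l\in\Pol$. Thus $a\otimes e_j\otimes b\mapsto a\,c_{\infty,j}\,b$ extends to a bounded operator $V_\infty:H\otimes\C^r\otimes H\to H^{\mathcal U}$.

This operator intertwines the left and right actions of the $*$-algebra $\Pol$, so $|V_\infty|$ commutes with both. The vectors $g_j=|V_\infty|(1\otimes e_j\otimes1)$ therefore satisfy
\[
\langle ag_jb,g_k\rangle=\langle a\,c_{\infty,j}\,b,c_{\infty,k}\rangle=\lim_n\langle ac_{n,j}b,c_{n,k}\rangle.
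\]
With $g_{n,j}=g_j$ we obtain \eqref{eq:gram}. The $g_j$ are unit vectors and do not depend on $n$, so \eqref{eq:kappa} defines a normal state $\kappa$.
\end{proof}

We can now prove the quantum substitute for the existence of switching elements. It is essential that $\kappa$ does not depend on $F$ or $\delta$, and that $D$ does not depend on $\om'$.

\begin{proposition}\label{prop:switch}
Let $\kappa$ and $\sigma_n$ be as in Lemma~\ref{lem:gram}. Let $F\subset\Irr$ be finite and let $\delta>0$. For every sufficiently large $n$ there is a unital completely positive map $D:\DD\to\DD$ such that
\[
\big|(\om*\sigma_n*\om')(D(x))-(\om*\kappa)(x)\big|\leq\delta\|x\|
\]
for all $x\in\DD$ and all states $\om,\om'$ supported in $F$.
\end{proposition}
\begin{proof}
Let $X\subset H$ be the span of the coefficients of the representations in $F$. We again drop the index $n$. On the finite dimensional Hilbert space $X\otimes\C^r\otimes X$, define
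\[
V(a\otimes e_j\otimes b)=a\,c_j\,b\in H,\qquad V'(a\otimes e_j\otimes b)=a\,g_j\,b\in H\otimes\C^r\otimes H.
\]
Fix an orthonormal basis of $X$. The matrix entries of $V^*V-V'^*V'$ are then the differences that appear in \eqref{eq:gram}, for a fixed finite list of pairs $(a'^*a,\,bb'^*)$. Hence $\|V^*V-V'^*V'\|_\HS^2=o(r)$ as $n\to\infty$. The Powers--St\o rmer inequality \cite{PS} and the Cauchy--Schwarz inequality give
\[
\big\||V|-|V'|\big\|_\HS^2\leq\|V^*V-V'^*V'\|_1\leq(\dim X)\sqrt r\,\|V^*V-V'^*V'\|_\HS=o(r).
\]

Both target spaces are separable and infinite dimensional. So we can write $V=J|V|$ and $V'=J'|V'|$ with isometries $J$ and $J'$, and cho ose a unitary $Y:H\to H\otimes\C^r\otimes H$ with $YJ=J'$. Then $Z=YV-V'$ satisfies $\|Z\|_\HS^2=o(r)$. Define
\[
D(x)=E\big(Y^*(x\otimes1\otimes1)Y\big).
\]

Let $(a_i)$ and $(b_k)$ be columns of $\om$ and $\om'$ with entries in $X$, and put $\zeta_{ijk}=r^{-1/2}a_i\otimes e_j\otimes b_k$. By Lemma~\ref{lem:col}(i) and (ii),
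\[
(\om*\sigma*\om')(D(x))=\sum_{i,j,k}\langle(x\otimes1\otimes1)YV\zeta_{ijk},YV\zeta_{ijk}\rangle.
\]
By Lemma~\ref{lem:col}(i) and (iii) together with \eqref{eq:kappa},
\[
\sum_{i,j,k}\langle(x\otimes1\otimes1)V'\zeta_{ijk},V'\zeta_{ijk}\rangle=\kappa\big((\om\otimes\id)\Delta(x)\big)=(\om*\kappa)(x).
\]
Taking $x=1$ shows that the families $(YV\zeta_{ijk})$ and $(V'\zeta_{ijk})$ are unit vectors in the Hilbert direct sum over $i,j,k$.

The positive operators $\sum_i\langle\,\cdot\,,a_i\rangle a_i$ and $\sum_k\langle\,\cdot\,,b_k\rangle b_k$ have trace one, so they are contractions. Hence $\sum_{i,j,k}\|Z\zeta_{ijk}\|^2\leq\|Z\|_\HS^2/r$. The two expressions above therefore differ by at most $2\|x\|\,\|Z\|_\HS/\sqrt r$. This bound is independent of $\om$ and $\om'$, and it is at most $\delta\|x\|$ for large $n$.
\end{proof}

\section{Faithful Poisson boundaries}\label{sec:main}

We now combine switching states at infinitely many scales. The heavy-tailed distribution of the scales and the use of records come from \cite{FHTV}. In place of the disjointness of sets of words used there, we compose the maps $D$ of Proposition~\ref{prop:switch}.

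\begin{proposition}\label{prop:walk}
Let $\G$ be a non-trivial ICC discrete quantum group of Kac type, and let $\kappa$ be as in Lemma~\ref{lem:gram}. There is a faithful symmetric state $\mu$ on $\G$ such that the cokernel of the action on $H^\infty(\G,\mu)$ contains $P_\kappa(\DD)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the state $\mu$.} Enumerate $\Irr=\{t_1,t_2,\dots\}$ and put $\phi_m=\frac12(\tr_{t_m}+\tr_{\bar t_m})$. Choose finitely supported states $\kappa_m$ with $\|\kappa-\kappa_m\|\leq2^{-m}$. Choose integers $2\leq\ell_1\leq\ell_2\leq\cdots$ with
\[
\Big(1-\frac1{m+1}\Big)^{\ell_m-1}\leq2^{-m}.
\]

We select finitely supported symmetric states $\beta_m$ and maps $D_m$ by induction. Let $K_m$ be the union of $\{e\}$, the supports of $\phi_j$ and $\kappa_j$ for $j\leq m$, and the supports of $\beta_j$ for $j<m$. Put $F_m=K_m^{\ell_m}$. By Proposition~\ref{prop:switch} and \eqref{eq:frob}, we can take for $\beta_m$ one of the states $\sigma_n$, and find a unital completely positive map $D_m$, with the following two properties.
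\begin{itemize}
\item[(a)] $|(\om*\beta_m*\om')(D_m(x))-(\om*\kappa)(x)|\leq2^{-m}\|x\|$ for all states $\om,\om'$ supported in $F_m$.
\item[(b)] The set $\Omega_m=F_m(\supp\beta_m)F_m$ is disjoint from $F_m\cup\Omega_1\cup\dots\cup\Omega_{m-1}$.
\end{itemize}
The sets $K_m$ and $F_m$ increase to $\Irr$. Define states
\[
\mu_n=n\sum_{m\geq n}\frac1{m(m+1)}\big((1-2^{-m})\beta_m+2^{-m}\phi_m\big),
\]
and let $\mu=\mu_1$. This state is faithful and symmetric.

\smallskip
\emph{Step 2: a test element.} Fix $n\geq1$ and $x\in\DD$ with $\|x\|\leq1$. Let $z_m=\sum_{s\in\Omega_m}p_s$, and define
\[
y_n=x,\qquad y_{m+1}=(1-z_m)y_m+z_mD_m(y_m)\qquad(m\geq n).
\]
The $z_m$ are mutually orthogonal central projections, so $\|y_m\|\leq1$ and the $y_m$ converge blockwise to an element $y_\infty$. By (b),
\begin{equation}\label{eq:y}
z_my_l=z_mD_m(y_m)\quad(n\leq m<l\leq\infty),\qquad p_sy_l=p_sx\quad(s\in F_n,\ n\leq l\leq\infty).
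\end{equation}

We will show that for every state $\om$ supported in $K_n$ and every $k\geq1$,
\begin{equation}\label{eq:goal}
\big|(\om*\mu_n*\mu^{*(k-1)})(y_\infty)-(\om*\kappa)(x)\big|\leq\frac2n+14\cdot2^{-n}.
\end{equation}

\smallskip
\emph{Step 3: records.} Let $X_1,X_2,\dots$ be independent random integers. For $k\geq2$ let $\mathbb P(X_k=m)=\frac1{m(m+1)}$, and let $X_1$ have this law conditioned on $X_1\geq n$. Independently for each $k$, put $\theta_k=\phi_{X_k}$ with probability $2^{-X_k}$, and $\theta_k=\beta_{X_k}$ otherwise. Let $w_0=\ep$ and $w_k=\theta_1*\dots*\theta_k$. The random state $w_k$ has expected value $\mu_n*\mu^{*(k-1)}$.

For $m\geq n$, let $T_m<T_m'$ be the first two indices $k$ with $X_k\geq m$. The variables $X_{T_m}$ and $X_{T_m'}$ are independent, and each equals $m$ with probability $\frac1{m+1}$. Consider the three events
\[
X_{T_m}=X_{T'_m}=m;\qquad X_{T_m}=m\ \text{ and }\ \theta_{T_m}\neq\beta_m;\qquad T_{m+1}>\ell_m.
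\]
Their probabilities are at most $(m+1)^{-2}$, $2^{-m}$ and $2^{-m}$. So with probability at least $1-\frac1n-4\cdot2^{-n}$, none of them occurs for any $m\geq n$. Fix such an outcome.

Define $k_1=1$, $m_j=X_{k_j}$ and $k_{j+1}=T_{m_j+1}$. Then $n\leq m_1<m_2<\cdots$ and $k_j=T_{m_j}$. By the choice of the outcome,
\[
\theta_{k_j}=\beta_{m_j},\qquad k_{j+1}\leq\ell_{m_j},\qquad X_k<m_j\ \text{ for all }k<k_{j+1}\text{ with }k\neq k_j.
\]
In particular, $\theta_k$ is supported in $K_{m_j}$ for all $k<k_{j+1}$ with $k\neq k_j$.

\smallskip
\emph{Step 4: decoding.} Let $\om$ be a state supported in $K_n$, and put
\[
\gamma_j=(\om*w_{k_j-1}*\kappa)(y_{m_j}).
\]
The state $\om*w_{k_j-1}$ is supported in $F_{m_j}$. If $\om'$ is also supported in $F_{m_j}$, then $\om*w_{k_j}*\om'$ is supported in $\Omega_{m_j}$. So \eqref{eq:y} and (a) give
\begin{equation}\label{eq:step}
\big|(\om*w_{k_j}*\om')(y_l)-\gamma_j\big|\leq2^{-m_j}\qquad(m_j<l\leq\infty).
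\end{equation}
We apply this twice. First, let $k_j\leq k<k_{j+1}$, and take $l=\infty$ and $\om'=\theta_{k_j+1}*\dots*\theta_k$, an empty product being $\ep$. This gives
\[
|(\om*w_k)(y_\infty)-\gamma_j|\leq2^{-m_j}.
\]
Second, take $l=m_{j+1}$ and $\om'=\theta_{k_j+1}*\dots*\theta_{k_{j+1}-1}*\kappa_{m_j}$. Here the error $\kappa$ made at scale $m_{j+1}$ is absorbed into the noise $\om'$ at scale $m_j$. As $\|\kappa-\kappa_{m_j}\|\leq2^{-m_j}$, we get
\[
|\gamma_{j+1}-\gamma_j|\leq2\cdot2^{-m_j}.
\]
Finally, $\om*\kappa_n$ is supported in $F_n$, where $y_{m_1}$ agrees with $x$. Since $w_{k_1-1}=\ep$, it follows that $|\gamma_1-(\om*\kappa)(x)|\leq2\cdot2^{-n}$.

Adding these estimates, we obtain
\[
|(\om*w_k)(y_\infty)-(\om*\kappa)(x)|\leq6\cdot2^{-n}\qquad(k\geq1).
\]
For the remaining outcomes the left side is at most $2$. Taking expected values proves \eqref{eq:goal}.

\smallskip
\emph{Step 5: harmonic elements.} Let $h_n$ be a weak* cluster point of the Ces\`aro means of $(P_\mu^k(y_\infty))_{k\geq0}$. Then $h_n\in H^\infty(\G,\mu)$ and $\|h_n\|\leq1$. By \eqref{eq:goal},
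\[
\big|\om\big(P_{\mu_n}(h_n)-P_\kappa(x)\big)\big|\leq\frac2n+14\cdot2^{-n}
\]
for every state $\om$ supported in $K_n$. Now let $n\to\infty$. The bounded sequence $P_{\mu_n}(h_n)$ lies in the cokernel and converges weak* to $P_\kappa(x)$.
\end{proof}

\begin{theorem}\label{thm:main}
For a countable discrete quantum group $\G$ of Kac type, the following are equivalent:
\begin{enumerate}
\item[(i)] $\LL$ is a factor;
\item[(ii)] $\G$ is ICC;
\item[(iii)] there is a faithful symmetric state $\mu$ on $\G$ such that the action of $\G$ on $H^\infty(\G,\mu)$ is faithful;
\item[(iv)] $\G$ has a faithful action admitting a faithful SAT state that is $\mu$-stationary for some generating state $\mu$.
\end{enumerate}
\end{theorem}
\begin{proof}
The equivalence of (i) and (ii) is Lemma~\ref{lem:factor}. Clearly (iii) implies (iv), and (iv) implies (ii) by Proposition~\ref{prop:coker}.

Assume (ii). We may suppose that $\G$ is non-trivial. Let $\mu$ be given by Proposition~\ref{prop:walk}, and let $\sN$ be the cokernel of the action on $H^\infty(\G,\mu)$. Let $p\in\sN$ be the support of the normal character $\ep|_\sN$. In any normal representation of $\DD$, the range of $p$ consists of the vectors on which $\sN$ acts by $\ep$. We will show that $p=p_e$.

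Choose $t\in\Irr$ with $\kappa(p_t)>0$, and let $x=P_\kappa(p_t)\in\sN$. By Frobenius reciprocity, $P_\om(p_t)$ has finite rank on $H$ whenever $\om$ is finitely supported. Hence $x$ is compact. Since $xp=\ep(x)p=\kappa(p_t)p$, the projection $p$ has finite rank.

The space $pH$ is spanned by the elements $v_{l\zeta}$, where $v$ is a representation and $\sN$ acts on $\zeta\in H_v$ by $\ep$. For any representation $u$,
\[
U^u_{kj}v_{l\zeta}=(\bar u\otimes v\otimes u)_{(k,l,j),\zeta'},\qquad\text{where }\zeta'=\sum_ie_i\otimes\zeta\otimes e_i.
\]
For $y\in\sN$, the element $(\Delta\otimes\id)\Delta(y)$ lies in $\sN\vtp\sN\vtp\sN$. It therefore acts on $\zeta'$ as $\Delta(y)$ on the two outer legs. The vector $\sum_ie_i\otimes e_i$ is invariant for $\bar u\otimes u$, so $y$ acts on $\zeta'$ by $\ep(y)$.

Thus $pH$ is invariant under the self-adjoint family of all $U^u_{kj}$. Proposition~\ref{prop:mix}(i), applied to $p-p_e$, gives $p=p_e$.

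It follows that $\sN$ contains all slices of $\Delta(p_e)$. The component of $\Delta(p_e)$ in $B(H_t)\otimes B(H_s)$ vanishes unless $t=\bar s$. For $t=\bar s$ it is the rank one projection onto $\sum_ie_i\otimes e_i$, whose slices span $B(H_s)$. So $\sN=\DD$, which is (iii).
\end{proof}

\begin{theorem}\label{thm:CD}
For a countable discrete quantum group $\G$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\G$ is Choquet--Deny;
\item[(ii)] $\G$ has no non-trivial ICC quotient;
\item[(iii)] $\G$ is of Kac type, and $L^\infty(\widehat\HH)$ is not a factor for any non-trivial closed quantum subgroup $\widehat\HH$ of $\hG$.
\end{enumerate}
More precisely, for every generating state $\mu$, the cokernel of the action on $H^\infty(\G,\mu)$ is contained in $\ell^\infty(\Gi)$. If $\G$ is of Kac type, equality holds for some faithful symmetric state $\mu$.
\end{theorem}
\begin{proof}
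The inclusion follows from Proposition~\ref{prop:coker} and Lemma~\ref{lem:largest}.

Suppose that $\G$ is of Kac type. Apply Theorem~\ref{thm:main} to $\Gi$, and let $\mu_0$ be the resulting state. The algebra $\DD$ has a faithful normal tracial state, so there is a faithful normal conditional expectation $E_0$ of $\DD$ onto $\ell^\infty(\Gi)$. Then
\[
\mu=\tfrac12(\mu_0\circ E_0+\mu_0\circ E_0\circ S)
\]
is a faithful symmetric extension of $\mu_0$. We have $H^\infty(\Gi,\mu_0)\subset H^\infty(\G,\mu)$, so the cokernel for $\mu$ contains $\ell^\infty(\Gi)$. This proves the last assertion.

Now (ii) implies (i) by the inclusion. If (i) holds, then $\G$ is of Kac type by Proposition~\ref{prop:Izumi}, and $\Gi$ is trivial by the last assertion. So (i) and (ii) are equivalent, and both imply that $\G$ is of Kac type. For such $\G$, Lemma~\ref{lem:factor} applied to the quotients of $\G$ shows that (ii) and (iii) are equivalent.
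\end{proof}

We do not know whether equality in Theorem~\ref{thm:CD} can always be attained when $\G$ is not of Kac type.

\section{Examples and applications}\label{sec:ex}

\subsection{Duals of compact quantum groups of type I}
Our first application extends Biane's theorem on duals of compact groups.

\begin{corollary}
Let $\G$ be a countable discrete quantum group of Kac type. If the universal $C^*$-algebra $C^u(\hG)$ has no factor representation of type $\mathrm{II}_1$, then $\G$ is Choquet--Deny. In particular, this holds when $C^u(\hG)$ is of type $\mathrm I$.
\end{corollary}
\begin{proof}
Let $\HH$ be a non-trivial ICC quotient of $\G$. By Lemma~\ref{lem:factor} and Proposition~\ref{prop:mix}(ii), $L^\infty(\widehat\HH)$ is an infinite dimensional factor with a tracial state. It is generated by a representation of $C^u(\hG)$, contrary to the hypothesis.
\end{proof}

For example, the duals of the half-liberated orthogonal groups $O_N^*$ are Choquet--Deny, since the irreducible representations of $C^u(O_N^*)$ have dimension at most two \cite{BD}.

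\subsection{Crossed products}
Let a countable group $\Gamma$ act by continuous automorphisms on a compact metrizable group $K$. Wang \cite{Wang} constructed a quantum group $\G$ of Kac type with $\LL=\Gamma\ltimes L^\infty(K)$. The irreducible representations of $\hG$ are the $\gamma\otimes s$ with $\gamma\in\Gamma$ and $s\in\mathrm{Irr}(K)$. The group $\Gamma$ is a quotient of $\G$, and $\G$ is amenable if $\Gamma$ is.

\begin{corollary}
Let $\G$ be as above.
\begin{enumerate}
\item[(i)] If all orbits of $\Gamma$ in $\mathrm{Irr}(K)$ are finite, then $\G$ is Choquet--Deny if and only if $\Gamma$ is.
\item[(ii)] If the action of $\Gamma$ on $K$ is essentially free and ergodic for the Haar measure, then $\G$ acts faithfully on the Poisson boundary of a faithful symmetric state.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Let $O$ be an orbit, and let $\psi$ be the average of the states $\tr_s$ over $s\in O$. Then $\lambda(\psi)$ is a $\Gamma$-invariant function on $K$, so $\psi$ is central. Hence $\psi=\ep$ on $\ell^\infty(\Gi)$, and so $\pi_s(x)=\ep(x)1$ for all $x\in\ell^\infty(\Gi)$ and $s\in O$. It follows that $\pi_{\gamma\otimes s}(x)=\pi_\gamma(x)1$ for all $\gamma$ and $s$. Thus $\Gi$ is a quotient of $\Gamma$, and $\G$ and $\Gamma$ have the same ICC quotients. Now apply Theorem~\ref{thm:CD}.

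(ii) In this case $\LL$ is a factor, and Theorem~\ref{thm:main} applies.
\end{proof}

Part (ii) applies to the shift action of $\mathbb Z$ on $K_0^{\mathbb Z}$, for any non-trivial compact metrizable group $K_0$. When $K_0$ is not abelian, this gives amenable quantum groups of Kac type that have faithful Poisson boundaries and are neither groups nor duals of groups.

\subsection{Minimal injective extensions}
The crossed product $\G\ltimes H^\infty(\G,\mu)$ is always injective \cite[Corollary 2.5]{KNR2}. Suppose that $\G$ is of Kac type and that the boundary has a \emph{uniquely stationary model}, that is, a weak* dense invariant unital $C^*$-subalgebra with a unique $\mu$-stationary state. Then the crossed product is a minimal injective extension of $\LL$ by \cite[Theorem 5.2]{KKM}. For amenable quantum groups we can say exactly when this conclusion holds for all $\mu$.

\begin{corollary}
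Let $\G$ be a countable amenable discrete quantum group of Kac type. Then $\G\ltimes H^\infty(\G,\mu)$ is a minimal injective extension of $\LL$ for every generating state $\mu$ if and only if $\G$ has no non-trivial ICC quotient. If $\G$ has such a quotient, then the Poisson boundary of some faithful symmetric state has no uniquely stationary model.
\end{corollary}
\begin{proof}
The algebra $\LL$ is injective \cite{Ruan}. So the extension is minimal exactly when it equals $\LL$, that is, when $H^\infty(\G,\mu)=\C$. Both assertions now follow from Theorem~\ref{thm:CD} and \cite[Theorem 5.2]{KKM}.
\end{proof}

\end{document}
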